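\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, latexsym}

\numberwithin{equation}{section}
\newtheorem{definition}[equation]{Definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\pf}{\noindent {\it Proof:} }
\newcommand{\done}{\hfill $\Box$ \medskip}

\begin{document}

\title{\bf A Hard Lefschetz Theorem for \\ Schur Classes and Schubert Classes \\ of Ample Bundles}
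\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be the cohomology of a projective manifold of dimension $n$, or more generally a
Hodge--Lefschetz module of weight $n$. Let $F$ be an ample bundle of rank $r$ on $V$.
We prove two results.
\begin{enumerate}
\item[{\rm (i)}] If $\lambda$ is a partition with at most $r$ parts and $j\leq n-|\lambda|$, then no
nonzero element of $V^j$ is killed by all the Schur classes $s_\mu(F)$ with $\mu\supseteq\lambda$.
This proves a conjecture of Larson and Stapledon, and makes their Hodge--Riemann inequality for
Schur classes strict.
\item[{\rm (ii)}] The corresponding statement holds for the Schubert classes of an ample flag, and for
the characteristic classes carried by an arbitrary subvariety of a flag variety.
\end{enumerate}
We also prove both results for $\ell$-adic cohomology in every characteristic.
\end{abstract}

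\section{Ample bundles on Hodge--Lefschetz modules}

The Schur classes of an ample vector bundle share many properties with the powers of an ample
divisor. They span the cone of numerically positive characteristic classes \cite{FL}, and they satisfy
the Hodge--Riemann relations in low bidegree (\cite{RT}, \cite{LuZ}). Their positivity persists in a purely
algebraic setting, where it has applications to matroids (\cite{LP}, \cite{LS}, \cite{Li}).
The hard Lefschetz theorem, however, fails for an individual Schur class; see Example \ref{ex:single}.
For Chern classes, the argument of S. Bloch and D. Gieseker \cite{BG} shows what to put in its place:
the classes $c_i,c_{i+1},\ldots,c_r$ have no \emph{common} kernel in degrees at most $n-i$.
M. Larson and A. Stapledon conjectured that an analogous statement holds for every Schur class
\cite[Conj.~5.10]{LS}. The purpose of this paper is to prove their conjecture, and to extend it from
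Schubert varieties in Grassmannians to all subvarieties of flag varieties.

\medskip
We work with the following objects. Up to the sign of the pairing and the indexing, our conventions are
those of \cite{Cat} and \cite[\S 2]{Li}.

\begin{definition}\label{def:hl}\rm
A {\it Hodge--Lefschetz module of weight $n$} is a finite-dimensional graded real vector space
$V=V^0\oplus\cdots\oplus V^{2n}$ with a Hodge structure of weight $j$ on each $V^j$ and a
$(-1)^j$-symmetric pairing $V^j\times V^{2n-j}\to\R$. We require that $V^{p,q}$ be dual to
$V^{n-p,n-q}$ and orthogonal to the other Hodge components.
An {\it operator of type $(i,i)$} is a real self-adjoint endomorphism sending each $V^{p,q}$ into
$V^{p+i,q+i}$. An operator $h$ of type $(1,1)$ has the {\it hard Lefschetz property} if
$h^{n-j}:V^j\to V^{2n-j}$ is bijective for $j\leq n$. It {\it polarizes} $V$ if, in addition, the
Hermitian form
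\[
(\sqrt{-1})^{\,p-q}(-1)^{j(j-1)/2}\langle h^{n-j}u,\overline v\rangle
\]
is positive definite on $V^{p,q}\cap\ker h^{n-j+1}$ whenever $p+q=j\leq n$.
\end{definition}

We fix such a module $V$ and a commutative graded algebra $A=\R\oplus A^1\oplus\cdots\oplus A^n$ of
operators on $V$, where $A^i$ has type $(i,i)$. We also fix $h\in A^1$ that polarizes $V$.

A {\it bundle} $F$ of rank $r$ on $V$ is a sequence of operators $c_i(F)\in A^i$ $(1\leq i\leq r)$,
with $c_0(F)=1$. We regard these as the elementary symmetric functions of formal roots $x_1,\ldots,x_r$.
Direct sums and tensor products are defined by the usual formulas, and for $u\in A^1$ the twist
$F\langle u\rangle$ has roots $x_i+u$. For a partition $\lambda$, the {\it Schur class}
$s_\lambda(F)\in A^{|\lambda|}$ is the Schur polynomial $s_\lambda(x_1,\ldots,x_r)$.
Thus $s_{(1^i)}(F)=c_i(F)$, and $s_\lambda(F)=0$ if $\lambda$ has more than $r$ parts.

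\begin{definition}\label{def:ample}\rm
For a bundle $F$ of rank $r\geq 1$, set
\[
B(F)=V[z]\,\big/\,\bigl(z^r-c_1(F)z^{r-1}+\cdots+(-1)^rc_r(F)\bigr)V[z],
\]
and let $\zeta$ denote multiplication by $z$. This is a Hodge--Lefschetz module of weight $n+r-1$
under the pairing $\langle z^iu,z^kv\rangle=\langle u,s_{(i+k-r+1)}(F)v\rangle$, where $s_{(i)}=0$
for $i<0$. Let $\cC\subseteq A^1$ be a nonempty, relatively open, convex cone of polarizing operators.
We call $F$ {\it $\cC$-nef} if every element of $\cC+\R_{>0}\zeta$ polarizes $B(F)$.
We call $F$ {\it ample} if it is $\R_{>0}h$-nef and $\zeta$ has the hard Lefschetz property on $B(F)$.
\end{definition}

\begin{example}\label{ex:basic}\rm
\begin{enumerate}
\item[{\rm (i)}] An ample vector bundle on a projective manifold $X$ is ample on $V=H^*(X,\R)$.
So is $E\langle h\rangle$, when $E$ is a nef vector bundle and $h$ a K\"ahler class on a compact
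K\"ahler manifold $X$.
\item[{\rm (ii)}] Larson and Stapledon take for $V$ a graded algebra with the K\"ahler package with
respect to a cone $\mathcal K$; its degree $k$ part is our $V^{2k}=V^{k,k}$. Their ampleness hypothesis
\cite[Thm.~1.4]{LS} is that $F$ be $\mathcal K$-nef and that $\zeta$ have the hard Lefschetz property.
Such an $F$ is ample in our sense, for any $h\in\mathcal K$.
\item[{\rm (iii)}] Let $\mathcal S^\vee$ be the dual tautological class of a matroid of positive rank,
and let $h$ be an ample class on the permutohedral variety. Then $\mathcal S^\vee\langle h\rangle$ is
ample by \cite[Thm.~1.4]{LP}, whether or not the matroid is realizable.
\end{enumerate}
\end{example}

Our first main result concerns Schur classes.

\begin{theorem}\label{thm:schur}
Let $F$ be an ample bundle of rank $r$ on $V$. Let $\lambda$ be a partition with at most $r$ parts,
and let $a\in V^j$ with $j\leq n-|\lambda|$. If $s_\mu(F)a=0$ for all partitions
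$\mu\supseteq\lambda$, then $a=0$.
\end{theorem}

The second main result requires some more notation.

\begin{definition}\label{def:flag}\rm
Fix integers $0=r_0<r_1<\cdots<r_m=r$, and put $b_i=r_i-r_{i-1}$. A {\it flag} $F_\bullet$ on $V$
consists of bundles $G_1,\ldots,G_m$ of ranks $b_1,\ldots,b_m$. It is {\it ample} if
$F_i=G_1\oplus\cdots\oplus G_i$ is ample for $1\leq i\leq m$.
\end{definition}

For instance, a chain of quotients $E=F_m\twoheadrightarrow\cdots\twoheadrightarrow F_1
\twoheadrightarrow F_0=0$ of an ample vector bundle gives an ample flag, with $G_i=\ker(F_i\to F_{i-1})$.

Let $\Lambda$ be the ring of polynomials in $x_1,\ldots,x_r$ that are symmetric in each block
$x_{r_{i-1}+1},\ldots,x_{r_i}$. Taking the $i$th block to be the roots of $G_i$, we may evaluate
$g\in\Lambda$ to get $g(F_\bullet)\in A$. Choose $N>n+r$, and let $T$ be the variety of flags of
quotients $\C^N\twoheadrightarrow Q_m\twoheadrightarrow\cdots\twoheadrightarrow Q_1$ of ranks
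$r_m,\ldots,r_1$. Evaluation at the universal flag is a surjection $\Lambda\to H^*(T,\R)$ whose
kernel lies in polynomial degrees greater than $N-r$. Hence $g\mapsto g(F_\bullet)$ induces an
algebra homomorphism
\[
\varphi:H^*(T,\R)\to A.
\]

\begin{theorem}\label{thm:main}
Let $F_\bullet$ be an ample flag on $V$. Let $Y$ be a smooth connected projective variety, and let
$f:Y\to T$ be generically finite onto a subvariety of codimension $e$. Let $a\in V^j$ with
$j\leq n-e$. If $\varphi(f_*y)a=0$ for all $y\in H^*(Y,\R)$, then $a=0$.
\end{theorem}

For the cohomology of a variety, the ground field may be arbitrary. Tate twists are suppressed.

\begin{theorem}\label{thm:ladic}
Let $X$ be a smooth connected projective variety of dimension $n$ over an algebraically closed field
$\K$, and let $\ell$ be a prime invertible in $\K$. Then Theorems \ref{thm:schur} and \ref{thm:main}
hold for $V=H^*(X,\Ql)$ and any ample vector bundle on $X$, respectively any chain of quotients of
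such a bundle. Here $T,Y,f$ are defined over $\K$ and all cohomology has coefficients in $\Ql$.
\end{theorem}

\begin{remark}\rm
In the setting of Example \ref{ex:basic}(ii), with $j=2k=n-|\lambda|$, Theorem \ref{thm:schur} gives
\cite[Conj.~5.10]{LS}. Larson and Stapledon verified the conjecture for certain shapes, among them
$(1^i)$ and $(2,1^i)$ \cite[Ex.~5.12, 5.13]{LS}. The case $j=0$ follows from the positivity theorems in
\cite{FL} and \cite[Thm.~1.4]{LS}. On a projective manifold, the class $s_\lambda$ by itself is known to be
injective on $H^{p,q}$ with $p+q=n-|\lambda|$ when $(p,q)=(1,1)$ \cite{RT}, and more generally when
$H^{p-2,q-2}=0$ \cite{LuZ}. Our theorems place no condition on the shape or the bidegree.
\end{remark}

Section 2 collects the results that we quote, and Section 3 sketches the argument.
Sections 4--7 contain the proofs of Theorems \ref{thm:main} and \ref{thm:schur}, together with the
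version for Schubert classes (Corollary \ref{cor:schubert}). Theorem \ref{thm:ladic} is proved in
Section 8. In Section 9 we give some consequences and show that the degree bound cannot be improved.

Several of our tools come from earlier work. Passing from the kernel of a top Chern class to the kernel of
$\zeta$ is the device of Bloch and Gieseker \cite{BG}. Writing a Schur or Schubert class as the direct image
of a top Chern class goes back to W. Fulton and R. Lazarsfeld (\cite{FL}, \cite{F2}); see also \cite{RT}.
The nefness of the bundle that we use for this purpose is a theorem of E. Li \cite{Li}, which builds on
\cite{LS} and on his work with W. Zheng \cite{LZ}. The study of a nef class through its weight filtration
follows M. de Cataldo and L. Migliorini \cite{dCM}, and O. Amini, J. Huh and M. Larson \cite{AHL}, who
applied the theorem of E. Cattani and A. Kaplan \cite{CK} to abstract Lefschetz modules.
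What we add is the comparison of leading terms in Sections 4 and 5, which turns the nefness
of that bundle into injectivity.

\section{Preliminaries}

We begin with the observation that ampleness leaves some room to spare.

\begin{lemma}\label{lem:twist}
If $F$ is ample, then $F\langle-\ep h\rangle$ is $\R_{>0}h$-nef for all sufficiently small $\ep>0$.
\end{lemma}
\pf
The operator $\zeta+th$ has the hard Lefschetz property on $B(F)$ for $t\geq0$. This is an open condition,
so it holds for $t>-\ep_0$ with some $\ep_0>0$. On this interval the primitive subspaces vary
continuously, and the Hermitian forms of Definition \ref{def:hl} are nondegenerate on them. The forms
are positive definite for $t>0$, hence for all $t>-\ep_0$.
A translation of the variable $z$ identifies $B(F\langle-\ep h\rangle)$ with $B(F)$, preserves the
pairing, and carries the hyperplane operator to $\zeta-\ep h$. So any $\ep<\ep_0$ will do.
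\done

Let $\nu$ be a nilpotent operator on a finite-dimensional vector space $M$. Choose a Jordan basis. In a
string $v,\nu v,\ldots,\nu^lv$ of this basis, give $\nu^iv$ the weight $l-2i$. The span $W_k(\nu)$ of
the basis vectors of weight at most $k$ does not depend on the basis, and is stable under all operators
commuting with $\nu$. These spaces form the {\it weight filtration} of $\nu$.

\begin{lemma}\label{lem:weight}
We have $\ker\nu\subseteq W_0(\nu)$, and $W_{-k}(\nu)\subseteq\nu^kM$ for $k\geq0$.
\end{lemma}
\pf
The last vector of a string has weight $-l\leq0$. If $l-2i\leq-k$, then $i\geq k+(l-i)\geq k$.
\done

\begin{lemma}\label{lem:ck} {\rm \cite[Thm.~3.3]{CK}}
Let $\nu_1,\nu_2,\nu_3$ be commuting operators of type $(1,1)$ on a Hodge--Lefschetz module $M$.
Assume that $t_1\nu_1+t_2\nu_2+t_3\nu_3$ polarizes $M$ whenever $t_1,t_2,t_3>0$.
Put $\Gr_k=W_k(\nu_1)/W_{k-1}(\nu_1)$, and let $\overline\nu_2$ be the operator induced by $\nu_2$ on
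$\Gr_k$. Then for all $i,k$, the image of $W_i(\nu_1+\nu_2)\cap W_k(\nu_1)$ in $\Gr_k$ is
$W_{i-k}(\overline\nu_2)$.
\end{lemma}

The theorem in \cite{CK} is phrased for nilpotent orbits. By \cite[Thm.~3.1]{Cat}, the data of Lemma
\ref{lem:ck} define a nilpotent orbit in three variables. Fixing the third variable, with large
imaginary part, leaves a nilpotent orbit with monodromy logarithms $\nu_1,\nu_2$. For this orbit, the
theorem says that $W(\nu_1+\nu_2)$ is the monodromy filtration of $\nu_2$ relative to $W(\nu_1)$, which
is the assertion above.

For a smooth projective variety $Y$, we write $V_Y=V\otimes H^*(Y,\R)$ and let $\Amp(Y)$ be the
real ample cone. The symbol $\boxtimes$ denotes the tensor product of a bundle on $V$ and a vector
bundle on $Y$; the result is a bundle on $V_Y$.

\begin{lemma}\label{lem:li} {\rm \cite[Thm.~3.3]{Li}}
Let $F_\bullet$ be a flag on $V$ such that each $F_i$ is $\cC$-nef. Let
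$U_1\twoheadrightarrow\cdots\twoheadrightarrow U_m$ be vector bundles on $Y$, with $U_1$ nonzero and
globally generated. Then $\bigoplus_iG_i\boxtimes U_i$ is $(\cC+\Amp(Y))$-nef on $V_Y$.
\end{lemma}

Theorem \ref{thm:schur} uses only the case $m=1$, which is \cite[Prop.~3.4]{Li}.

Finally we recall some Schubert calculus (see \cite{F1}, \cite{F2}). Call a permutation $w$
{\it compatible} if its descents are among $r_1,\ldots,r_m$, and write $|w|$ for its length.
The Schubert polynomial $\fS_w$ then lies in $\Lambda$; it is nonzero and has nonnegative coefficients.
For compatible $w\in S_N$, its image $\sigma_w\in H^*(T)$ is the class of a Schubert variety
$\Omega_w$ of codimension $|w|$. These classes form a basis of $H^*(T)$, in which every effective
cycle has nonnegative coordinates. The variety $\Omega_w$ is the union of the Schubert cells indexed by
the compatible $v\in S_N$ with $v\geq w$ in the Bruhat order. When $m=1$, the $\fS_w$ are the Schur
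polynomials $s_\lambda(x_1,\ldots,x_r)$ with at most $r$ parts, and the Bruhat order is inclusion of
partitions.

\section{An outline of the proof for Theorem \ref{thm:main}}

We construct a bundle $\cF$ of rank $R=\dim T$ on $V_Y$ such that the hypothesis on $a$ becomes the single
equation $c_R(\cF)(a\otimes1)=0$. If $\cF$ were ample, the argument of Bloch and Gieseker would finish the
proof. In general $\cF$ is not ample in the direction of $Y$, and $c_R(\cF)$ does have a kernel
in the relevant degree. What remains true is that $\cF\langle-\ep h\rangle$ is nef.

We therefore work in $M=B(\cF\langle-\ep h\rangle)$, where the equation produces a vector $b$ killed by
$\zeta+\ep h$. Filter $M$ by the degree in $V$. The graded pieces are $V^j\otimes M_0$, where $M_0$
plays the role of the cohomology of a fiber. This filtration is also the weight filtration of $h$.
Lemma \ref{lem:ck} then forces the leading term of $b$ to be divisible by $\zeta^{n-j}$.

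On the other hand, the leading term of $b$ can be computed. It is the tensor product of $a$ and an explicit
element of $M_0$. That element is not divisible by $\zeta^e$, because a certain Chern number of $Y$ is
positive. Since $n-j\geq e$, it follows that $a=0$.

\section{The polynomials $\chi$ and $\theta$}

In this section and the next, $Y$ is a smooth connected projective variety of dimension $d$, and $\cF$ is a
bundle of rank $R\geq1$ on $V_Y$ whose Chern operators lie in $A\otimes H^*(Y)$. Modulo
$A^{>0}\otimes H^*(Y)$, the operator $c_i(\cF)$ equals $1\otimes\gamma_i$ for a unique
$\gamma_i\in H^{2i}(Y)$. The classes $\gamma_i$ do not change when $\cF$ is twisted by an element of $A^1$.

\begin{definition}\label{def:chi}\rm
Fix $\ep\geq0$, and define
\[
\chi(z)=\sum_{i=0}^R(-1)^ic_i(\cF)z^{R-i},\qquad
\theta(z)=\frac{\chi(z)-\chi(-\ep h)}{z+\ep h}.
\]
Modulo $A^{>0}\otimes H^*(Y)$, these polynomials become
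\[
\chi_0(z)=\sum_{i=0}^R(-1)^i\gamma_iz^{R-i},\qquad
\theta_0(z)=\frac{\chi_0(z)-\chi_0(0)}{z}.
\]
Put $M=B(\cF)$ and $M_0=H^*(Y)[z]/(\chi_0)$. Multiplication by $z$ is denoted by $\zeta$ on $M$ and by
$\zeta_0$ on $M_0$.
\end{definition}

Each element of $M$ is represented by a unique polynomial of degree less than $R$. Let $L^j\subseteq M$
consist of the elements whose coefficients lie in $V^{\geq j}\otimes H^*(Y)$. Then $L^j$ is stable
under $\zeta$, and
\begin{equation}\label{eq:gr}
L^j/L^{j+1}=V^j\otimes M_0,\qquad\mbox{with $\zeta$ acting as $1\otimes\zeta_0$.}
\end{equation}
For $b\in L^j$, we refer to the image of $b$ in $V^j\otimes M_0$ as its {\it leading term}.

\begin{lemma}\label{lem:kernel}
The map $x\mapsto\theta(z)x$ is a bijection from the kernel of $c_R(\cF\langle\ep h\rangle)$ on $V_Y$
onto the kernel of $\zeta+\ep h$ on $M$. For $a\in V^j$, the element $\theta(z)(a\otimes1)$ lies in
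$L^j$ and has leading term $a\otimes\theta_0(z)$.
\end{lemma}
\pf
Observe that $\chi(-\ep h)=(-1)^Rc_R(\cF\langle\ep h\rangle)$. Let $u(z)\in V_Y[z]$ have degree less than
$R$. Since $\chi$ is monic of degree $R$, the class of $u(z)$ is killed by $\zeta+\ep h$ if and only if
$(z+\ep h)u(z)=\chi(z)x$ for some $x\in V_Y$. Now
$\chi(z)x=(z+\ep h)\theta(z)x+\chi(-\ep h)x$. By uniqueness of division by $z+\ep h$, the equation
holds exactly when $u(z)=\theta(z)x$ and $\chi(-\ep h)x=0$. As $\theta$ is monic of degree $R-1$, the
first assertion follows. The second is immediate from Definition \ref{def:chi}.
\done

\begin{lemma}\label{lem:fiber}
Assume that $e=R-d$ is positive and $\gamma_d\neq0$. Then $\theta_0(z)\notin\zeta_0^eM_0$.
\end{lemma}
\pf
We have $\gamma_i=0$ for $i>d$, so $z^e$ divides $\chi_0(z)$. Consequently
$M_0/\zeta_0^eM_0=H^*(Y)[z]/(z^e)$. In this ring $\theta_0(z)$ equals $(-1)^d\gamma_dz^{e-1}$, which is
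not zero.
\done

\section{The kernel of $\zeta+\ep h$}

We keep the notation of Section 4. In addition we assume that $\ep>0$ and that $\cF$ is
$(\R_{>0}h+\Amp(Y))$-nef.

\begin{lemma}\label{lem:relative}
For all $i,j$, the leading terms of the elements of $L^j\cap W_i(\zeta+\ep h)$ form the subspace
$V^j\otimes W_{i-n+j}(\zeta_0)$.
\end{lemma}
\pf
The operator $h$ acts on $M$ through the coefficients of a polynomial in $z$. So, as a module over $\R[h]$,
the space $M$ is a direct sum of copies of $V$. By the hard Lefschetz property, $V$ has a homogeneous Jordan
basis for $h$ in which the vectors of degree $j$ have weight $n-j$. Therefore
\[
W_k(\ep h)=L^{n-k}\qquad\mbox{for all $k$.}
\]
Pick $\eta\in\Amp(Y)$. Since $\cF$ is nef, every positive combination of $\ep h$, $\zeta$, $\eta$
polarizes $M$. Apply Lemma \ref{lem:ck} to these three operators, with $k=n-j$. By (\ref{eq:gr}) the
induced operator on $\Gr_k$ is $1\otimes\zeta_0$, whose weight filtration is $V^j\otimes W(\zeta_0)$.
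\done

\begin{lemma}\label{lem:divisible}
Let $j\leq n$, and let $b\in L^j$ be killed by $\zeta+\ep h$. Then the leading term of $b$ lies in
$V^j\otimes\zeta_0^{n-j}M_0$.
\end{lemma}
\pf
By Lemma \ref{lem:weight} we have $b\in W_0(\zeta+\ep h)$. By Lemma \ref{lem:relative}, the leading term of
$b$ lies in $V^j\otimes W_{-(n-j)}(\zeta_0)$. Now apply the second part of Lemma \ref{lem:weight}.
\done

We obtain a form of the Bloch--Gieseker theorem for a bundle that is only nef along $Y$.

\begin{theorem}\label{thm:bg}
Assume that $e=R-d$ is positive and $\gamma_d\neq0$. Then
$c_R(\cF\langle\ep h\rangle)(a\otimes1)\neq0$ for every nonzero $a\in V^j$ with $j\leq n-e$.
\end{theorem}
\pf
Suppose that $c_R(\cF\langle\ep h\rangle)(a\otimes1)=0$. By Lemma \ref{lem:kernel}, the element
$b=\theta(z)(a\otimes1)$ is killed by $\zeta+\ep h$ and has leading term $a\otimes\theta_0(z)$.
Since $n-j\geq e$, Lemma \ref{lem:divisible} places this leading term in $V^j\otimes\zeta_0^eM_0$.
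As $a\neq0$, we get $\theta_0(z)\in\zeta_0^eM_0$, contrary to Lemma \ref{lem:fiber}.
\done

\section{The incidence bundle}

The results of this section hold both in the Hodge setting, where $\K=\C$, and in the setting of Theorem
\ref{thm:ladic}. On $T$, let $K_i$ be the kernel of $\K^N\to Q_i$, so that
$K_1\supset\cdots\supset K_m\neq0$. Put
\[
R=\dim T=\sum_{i=1}^mb_i(N-r_i).
\]

\begin{definition}\label{def:H}\rm
Let $E=F_m\twoheadrightarrow\cdots\twoheadrightarrow F_1$ be vector bundles of ranks $r_m,\ldots,r_1$ on a
variety $X$. Let $E_i$ be the kernel of $E\to F_i$, let $E_0=E$, and let $G_i=E_{i-1}/E_i$.
On $X\times T$, we define $\cH(E)$ to be the quotient of $\Hom(\K^N,E)$ by the subbundle of maps
$\psi$ such that $\psi(K_i)\subseteq E_i$ for all $i$.
\end{definition}

\begin{lemma}\label{lem:H}
The vector bundle $\cH(E)$ has a filtration with quotients $G_i\boxtimes K_i^\vee$ $(1\leq i\leq m)$.
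If $X=T$ and $E=Q_m$ with its universal chain of quotients, then $c_R(\cH(E))$ is the class of the diagonal.
\end{lemma}
\pf
In local bases adapted to the two flags, the conditions on $\psi$ say that a fixed set of matrix entries
vanishes. These entries are the coordinates of the maps $K_i\to G_i$. Hence the images of the bundles
$\Hom(\K^N,E_{i-1})$ filter $\cH(E)$, with quotients $\Hom(K_i,G_i)$.
When $X=T$, the universal map $\K^N\to Q_m$ on the first factor gives a section of $\cH(E)$. Its zero
scheme is defined by the conditions $K_i(t')\subseteq K_i(t)$ for $(t,t')\in T\times T$. This is the
diagonal, which has codimension $R$.
\done

Now let $F_\bullet$ be a flag on $V$, and let $f:Y\to T$ be as in Theorem \ref{thm:main}. Thus $d=\dim Y=R-e$.

\begin{definition}\label{def:inc}\rm
The {\it incidence bundle} of $F_\bullet$ and $f$ is the bundle of rank $R$ on $V_Y$ given by
\[
\cF(F_\bullet)=\bigoplus_{i=1}^mG_i\boxtimes f^*K_i^\vee.
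\]
\end{definition}

\begin{lemma}\label{lem:cauchy}
For $a\in V$ and $y\in H^*(Y)$ of even degree,
\[
\Bigl(1\otimes\int_Y\Bigr)\Bigl(c_R(\cF(F_\bullet))(a\otimes y)\Bigr)=\varphi(f_*y)a.
\]
In particular, if $\varphi(f_*y)a=0$ for all $y$, then $c_R(\cF(F_\bullet))(a\otimes1)=0$.
\end{lemma}
\pf
Let $\{\sigma_w^\vee\}$ be the basis of $H^*(T)$ dual to $\{\sigma_w\}$. The class of the diagonal is
$\sum_w\sigma_w\otimes\sigma_w^\vee$. Applying the homomorphism $\varphi\otimes f^*$ to the second
assertion of Lemma \ref{lem:H}, and using the first, we find
\begin{equation}\label{eq:cauchy}
c_R(\cF(F_\bullet))=\sum_w\varphi(\sigma_w)\otimes f^*\sigma_w^\vee.
\end{equation}
The formula follows, because $f_*y=\sum_w\bigl(\int_Yy\,f^*\sigma_w^\vee\bigr)\sigma_w$. The last
assertion follows from Poincar\'e duality on $Y$.
\done

\begin{lemma}\label{lem:positive}
Assume $e\leq n$. For the bundle $\cF(F_\bullet)$, the class $\gamma_d$ is nonzero.
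\end{lemma}
\pf
The $\gamma_i$ are the Chern classes of $U=\bigoplus_i(f^*K_i^\vee)^{\oplus b_i}$. Since $N-r>n$, the
substitution $x_1=\cdots=x_r=t$ defines a homomorphism from $H^*(T)$ to the ring of polynomials in $t$
modulo $t^{n+1}$. Use this homomorphism in place of $\varphi$ in (\ref{eq:cauchy}). The left side becomes
$c_R(U\langle t\rangle)=\sum_i\gamma_it^{R-i}$. Write $f_*1=\sum_{|w|=e}n_w\sigma_w$, integrate over $Y$,
and compare the coefficients of $t^e$. The result is
\[
\int_Y\gamma_d=\sum_{|w|=e}n_w\,\fS_w(1,\ldots,1).
\]
Since $f_*1$ is the class of a nonzero effective cycle, the $n_w$ are nonnegative integers, not all zero.
Each $\fS_w(1,\ldots,1)$ is positive. Hence so is the sum.
\done

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:schur}}

\noindent {\bf Proof of Theorem \ref{thm:main}:}
We may assume $j\geq0$, so that $e\leq n$. If $e=0$, then $f_*1$ is a nonzero scalar and there is nothing to
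prove. Assume $e\geq1$.

By Lemma \ref{lem:twist}, there is $\ep>0$ such that every $F_i\langle-\ep h\rangle$ is $\R_{>0}h$-nef.
The bundle $f^*K_1^\vee$ is globally generated, and we have surjections
$f^*K_1^\vee\twoheadrightarrow\cdots\twoheadrightarrow f^*K_m^\vee$. So Lemma \ref{lem:li}, applied to
the flag with pieces $G_i\langle-\ep h\rangle$, shows that
\begin{equation}\label{eq:F}
\cF=\cF(F_\bullet)\langle-\ep h\rangle
\end{equation}
is $(\R_{>0}h+\Amp(Y))$-nef. The bundles $\cF$ and $\cF(F_\bullet)$ have the same classes $\gamma_i$,
so $\gamma_d\neq0$ by Lemma \ref{lem:positive}. By Lemma \ref{lem:cauchy}, the hypothesis on $a$ gives
$c_R(\cF\langle\ep h\rangle)(a\otimes1)=0$. Theorem \ref{thm:bg} now yields $a=0$.
\done

\begin{corollary}\label{cor:schubert}
Let $F_\bullet$ be an ample flag on $V$, let $w$ be a compatible permutation, and let $a\in V^j$ with
$j\leq n-|w|$. If $\fS_v(F_\bullet)a=0$ for all compatible $v\geq w$, then $a=0$.
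\end{corollary}
\pf
Take $N$ so large that $w\in S_N$, and let $f:Y\to\Omega_w\subseteq T$ be a Bott--Samelson resolution.
The map $f_*$ factors through the homology of $\Omega_w$. By the cell decomposition of $\Omega_w$, its
image lies in the span of the $\sigma_v$ with $v\geq w$. Since $\varphi(\sigma_v)=\fS_v(F_\bullet)$, the
result follows from Theorem \ref{thm:main}.
\done

\noindent {\bf Proof of Theorem \ref{thm:schur}:}
This is the case $m=1$ of Corollary \ref{cor:schubert}.
\done

\section{The proof of Theorem \ref{thm:ladic}}

Here no polarizations are available, and we replace Section 5 by an argument with perverse sheaves.
We use the following facts \cite[\S 5.4, \S\S 6.1--6.2]{BBD}. Let $g:Z\to Z'$ be a morphism of projective
varieties over $\K$, with $Z$ smooth and connected of dimension $D$. Then
\begin{equation}\label{eq:bbd}
Rg_*\Ql[D]\cong\bigoplus_t\cP_t[-t],
\end{equation}
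where $\cP_t$ is the $t$th perverse cohomology sheaf. Moreover, for an ample class $\zeta$ on $Z'$ and
$k\geq0$, the map
\begin{equation}\label{eq:hl}
\zeta^k:H^{-k}(Z',\cP_t)\to H^k(Z',\cP_t)
\end{equation}
is bijective.

\medskip
\noindent {\bf Proof of Theorem \ref{thm:ladic}:}
The deductions at the end of Section 7 are valid over $\K$, so it is enough to treat Theorem
\ref{thm:main}. As before we may assume $1\leq e\leq n-j\leq n$. Let $E=F_m$, and let $\cH$ be the pullback of
$\cH(E)$ to $X\times Y$. By Lemma \ref{lem:H}, its Chern classes are those of $\cF(F_\bullet)$. Consider
the projective bundles of rank one quotients
\[
Z=\PP(\cH),\qquad Z'=\PP(E^{\oplus N}),
\]
over $X\times Y$ and $X$ respectively. The dimension of $Z$ is $D=n+d+R-1$. Since $\cH$ is a quotient of
$E^{\oplus N}$, there is a morphism $g:Z\to Z'$ over $X$ with $g^*\mathcal O(1)=\mathcal O(1)$. The bundle
$E^{\oplus N}$ is ample \cite[Prop.~2.2]{Har}, so $\zeta=c_1(\mathcal O(1))$ is ample on $Z'$.

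Section 4 is purely algebraic, and we apply it to $\cF=\cF(F_\bullet)$ with $\ep=0$. Then $M=H^*(Z)$, and
$M_0=H^*(Z_x)$ for the fiber $Z_x$ over a point $x\in X$. By the projective bundle formula and the K\"unneth
formula, the higher direct images of $\Ql$ along $Z\to X$ form the constant sheaf with stalk $M_0$, and
$L^\bullet$ is the Leray filtration. By Lemmas \ref{lem:cauchy} and \ref{lem:kernel}, the class
\[
b=\theta(z)(a\otimes1)\in H^{j+2R-2}(Z)
\]
is killed by $\zeta$ and has leading term $a\otimes\theta_0(z)$.

Fix a decomposition (\ref{eq:bbd}). Since $j+2R-2-D=j-n+e-1$, it gives
\[
b=\sum_tb_t,\qquad b_t\in H^{j-n+e-1-t}(Z',\cP_t),\qquad\zeta b_t=0.
\]
For $t\geq0$ the degree $j-n+e-1-t$ is negative, so $b_t=0$ by (\ref{eq:hl}).

Next we pass to the fiber. Over an open neighborhood of $x$ on which the chain of quotients of $E$ is
trivial, $g$ is the product of the identity map and $g_x:Z_x\to Z'_x$. Hence the restriction of
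$\cP_t[-n]$ to $Z'_x$ is the $t$th perverse cohomology sheaf $\cP_{t,x}$ of $Rg_{x*}\Ql[D-n]$.
So (\ref{eq:bbd}) restricts to a decomposition of the same kind for $g_x$, and gives
\[
M_0=\bigoplus_tM_{0,t},\qquad M_{0,t}=H^*(Z'_x,\cP_{t,x}).
\]
The decomposition (\ref{eq:bbd}) also splits the Leray spectral sequence for $Z\to X$ into a direct sum.
A direct summand of a constant sheaf on $X$ is constant. Therefore the graded pieces of the $t$th summand of $M$
are the spaces $V^i\otimes M_{0,t}$. Since $b_t=0$ for $t\geq0$, it follows that
\[
a\otimes\theta_0(z)\in V^j\otimes\bigoplus_{t\leq-1}M_{0,t}.
\]

Suppose $a\neq0$. Then $\theta_0(z)$ lies in $\bigoplus_{t\leq-1}M_{0,t}$. It has degree $2R-2$, and
$2R-2-(D-n)=e-1$. So its component in $M_{0,t}$ belongs to $H^{e-1-t}(Z'_x,\cP_{t,x})$, where
$e-1-t\geq e$. By (\ref{eq:hl}) for $g_x$, each component is divisible by $\zeta_0^e$. This contradicts
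Lemmas \ref{lem:fiber} and \ref{lem:positive}. Hence $a=0$.
\done

\section{Some consequences and examples}

We return to the Hodge setting. Two examples mark the limits of Theorem \ref{thm:schur}.

\begin{example}\label{ex:sharp}\rm
The bound on $j$ is sharp. Let $X$ be an abelian variety of dimension $n$, and let $F$ be the sum of $r$
copies of an ample line bundle with class $h$. Each $s_\mu(F)$ is a multiple of $h^{|\mu|}$. Assume
$1\leq|\lambda|\leq n$ and put $j=n-|\lambda|+1$. Then $H^j(X,\R)$ contains a nonzero primitive class.
This class is killed by $h^{|\lambda|}$, and hence by $s_\mu(F)$ for all $\mu\supseteq\lambda$.
\end{example}

\begin{example}\label{ex:single}\rm
The classes $s_\mu(F)$ with $\mu\neq\lambda$ cannot all be omitted. Let $X=\PP^5\times\PP^5$, with
cohomology ring $\R[x,y]/(x^6,y^6)$, and let $F=\mathcal O(2,1)\oplus\mathcal O(1,4)$. Then
\[
s_{(2)}(F)=(2x+y)^2+(2x+y)(x+4y)+(x+4y)^2=7(x^2+3xy+3y^2).
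\]
The class $a=(x^2+3y^2)(x^2-3xy+3y^2)$ is nonzero and has degree $8=n-2$. It satisfies
$s_{(2)}(F)a=7(x^6+27y^6)=0$. See \cite[\S 9]{RT} and \cite{Li} for related failures of the higher
Hodge--Riemann relations.
\end{example}

Theorem \ref{thm:main} concerns the vectors $a\otimes1$. Our method also determines the size of the whole
kernel of the top Chern class.

\begin{theorem}\label{thm:rank}
Fix $V$, $h$ and $f:Y\to T$. The rank of $c_R(\cF(F_\bullet))$ on each graded piece of $V_Y$ is the same for
all ample flags $F_\bullet$ of the given ranks. In particular, it can be computed from the flag all of whose
roots are equal to $h$.
\end{theorem}
\pf
Take $\ep$ and $\cF$ as in (\ref{eq:F}), and put $\nu=\zeta+\ep h$. By Lemma \ref{lem:kernel}, the kernel
of $c_R(\cF(F_\bullet))$ is isomorphic to $\ker\nu$, with a shift of degrees by $2R-2$. The graded dimension of
$\ker\nu$ is determined by the graded dimensions of the spaces $W_i(\nu)$, as one sees from a homogeneous
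Jordan basis. By Lemma \ref{lem:relative}, the space $W_i(\nu)$ has the same graded dimension as
\[
\bigoplus_jV^j\otimes W_{i-n+j}(\zeta_0).
\]
This does not depend on $F_\bullet$, since $M_0$ and $\zeta_0$ do not. The flag with all roots $h$ is ample,
because in that case $B(F_i)=V\otimes H^*(\PP^{r_i-1},\R)$ and $\zeta$ is the sum of $h$ and the
hyperplane class.
\done

We close with two consequences of Theorem \ref{thm:schur}. In the setting of Example \ref{ex:basic}(ii),
let $|\lambda|=n-2k$. Larson and Stapledon define a subspace of $V^{2k}$ by explicit linear equations
depending on $\lambda$ and $h$, namely conditions (1) and (2) of \cite[Thm.~1.1]{LS}. Call its elements
{\it $\lambda$-primitive}. Their theorem states that every $\lambda$-primitive $a$ satisfies
$(-1)^k\langle a,s_\lambda(F)a\rangle\geq0$, with equality if and only if $s_\mu(F)a=0$ for all
$\mu\supseteq\lambda$.

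\begin{theorem}\label{thm:final}
Let $F$ be an ample bundle of rank $r$ on $V$, and let $\lambda$ be a partition with at most $r$ parts.
\begin{enumerate}
\item[{\rm (i)}] For all $i\geq n+|\lambda|$ we have
$V^i=\sum_{\mu\supseteq\lambda}s_\mu(F)\,V^{i-2|\mu|}$.
\item[{\rm (ii)}] In the setting of Example \ref{ex:basic}(ii), assume $|\lambda|=n-2k$. Then the form
$(-1)^k\langle a,s_\lambda(F)a\rangle$ is positive definite on the $\lambda$-primitive subspace of $V^{2k}$.
\end{enumerate}
\end{theorem}
\pf
(i) The operators $s_\mu(F)$ are self-adjoint. So the annihilator of the right side in $V^{2n-i}$ is their
common kernel. It is zero by Theorem \ref{thm:schur}, since $2n-i\leq n-|\lambda|$.

(ii) By Theorem \ref{thm:schur}, the case of equality in \cite[Thm.~1.1]{LS} occurs only for $a=0$.
\done

\end{document}
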